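\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\overline{\mathbb{E}}}
\newcommand{\hA}{\hat{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[The $\delta$-stable Bernstein threshold]{On the $\delta$-Stable Bernstein Threshold in $\R^{n+1}$ for Large $n$}
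\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete, two-sided, $\delta$-stable minimal hypersurface immersed in $\R^{n+1}$ is flat if $n$ is large and $\delta>\frac{(n-2)^2}{4(n-1)}+Cn^{-1/16}$, where $C$ is an absolute constant. No volume growth, properness, embeddedness or topological condition is assumed. There are smooth nonflat examples with $\delta=\frac{(n-2)^2}{4(n-1)}$, so the optimal threshold is $\frac{n-3}{4}+o(1)$. The proof replaces the volume bound by an estimate for the entropy of the heat kernel.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n\to\R^{n+1}$ be a two-sided minimal immersion with second fundamental form $A$, and let $\delta>0$. One calls $M$ \textit{$\delta$-stable} when
\begin{equation}\label{eq:stab}
\delta\int_M|A|^2\varphi^2\le\int_M|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(M).
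\end{equation}
For $\delta=1$ this is stability for the area functional. Complete stable hypersurfaces are flat for $n=2$ \cite{dCP,FCS,Pog}, $n=3$ \cite{CL}, $n=4$ \cite{CLMS}, $n=5$ \cite{Maz} and $n=6$ \cite{HLW7}, and they need not be flat for $n\ge7$ \cite{BDG,HS}. The stable Bernstein problem is thus the question of whether the number
\[
\delta^*(n):=\sup\{\delta:\text{ some complete nonflat }M^n\to\R^{n+1}\text{ is }\delta\text{-stable}\}
\]
is less than one. The question that makes sense in every dimension is to find $\delta^*(n)$.

Two examples suggest an answer. The catenoid is $\frac{n-2}{n}$-stable \cite{TZ}, and the quadratic cones of Simons \cite{Sim} are $\delta_n$-stable, where
\[
\delta_n:=\frac{(n-2)^2}{4(n-1)}=\frac{n-3}{4}+\frac1{4(n-1)} .
\]
Hong, Li and Wang \cite{HLW} proved that, for $n\ge3$ and $\delta>\max\{\frac{n-2}{n},\delta_n\}$, a complete $\delta$-stable hypersurface \textit{with Euclidean volume growth} is flat. This extends the theorems of Schoen--Simon--Yau \cite{SSY} and Bellettini \cite{Bel}. They also obtained volume bounds for $n=3,4$, and Ranieri \cite{Ran} combined these with a theorem of Florit-Simon to show that $\delta^*(3)=\frac13$ and $\delta^*(4)=\frac12$. For $n=5$ a partial range is given in \cite{HLW}.

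Removing the growth hypothesis is the hard part of the problem. The $\mu$-bubble arguments of \cite{CLMS,Maz,HLW} stop at $n=5$, and the Green function argument of \cite{HLW7} rests on computer-verified inequalities for $n=6$. For $n\ge7$ we know of no $\delta$-stable Bernstein theorem in the literature that is free of a growth hypothesis.

\subsection{The $\delta$-stable Bernstein theorem in high dimensions}

Our main result determines $\delta^*(n)$ up to an additive error that tends to zero.

\begin{theorem}[$\delta$-stable Bernstein Theorem]\label{thm:main}
There are absolute constants $n_0$ and $C_0$ with the following property. Let $n\ge n_0$ and
\[
\delta>\frac{(n-2)^2}{4(n-1)}+C_0\,n^{-1/16}.
\]
Then every complete, connected, two-sided, $\delta$-stable minimal hypersurface immersed in $\R^{n+1}$ is a hyperplane.
\end{theorem}

The quadratic cones are singular, so they do not by themselves bound $\delta^*(n)$ from below. Their smoothings do.

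\begin{proposition}\label{prop:leaf}
For every $n\ge8$ there is a smooth, complete, nonflat, properly embedded minimal hypersurface in $\R^{n+1}$ that is $\delta_n$-stable.
\end{proposition}

\begin{corollary}
For large $n$ we have $\delta_n\le\delta^*(n)\le\delta_n+C_0n^{-1/16}$. In particular,
\[
\lim_{n\to\infty}\Big(\delta^*(n)-\frac n4\Big)=-\frac34 .
\]
\end{corollary}

Point-picking \cite{Whi} turns Theorem \ref{thm:main} into a local estimate that needs no area bound.

\begin{corollary}[Curvature Estimate]
Let $n$ and $\delta$ be as in Theorem \ref{thm:main}. Every compact, two-sided, $\delta$-stable minimal immersion $M^n\to\R^{n+1}$ with boundary satisfies $|A|(x)\,d_M(x,\partial M)\le C(n,\delta)$.
\end{corollary}

\begin{remark}
We expect that $\delta^*(n)=\max\{\frac{n-2}{n},\delta_n\}$ for all $n\ge3$, but we do not prove this exact formula in any new dimension. In particular, the case $n=5$ raised in \cite{HLW} is not settled here. We have not computed $n_0$ or $C_0$, and the exponent $\frac1{16}$ is not optimized.
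\end{remark}

\subsection{Entropy in place of volume}

Let $H(x,y,t)$ be the heat kernel of $M$. Its Nash entropy, normalized to vanish on $\R^n$, is
\[
\cN(x,t):=-\int_MH(x,y,t)\log H(x,y,t)\,dy-\frac n2\log(4\pi et).
\]
If the heat kernel spreads like that of an $m$-dimensional space, then $\cN$ grows like $\frac{m-n}{2}\log t$. The next theorem says that $m-n$ is small. It is our substitute for Euclidean volume growth.

\begin{theorem}[Entropy Estimate]\label{thm:entropy}
There are absolute constants $n_0$ and $C$ with the following property. Let $n\ge n_0$ and $\delta\ge\frac{n-3}{4}$. Let $M^n\to\R^{n+1}$ be a complete, connected, two-sided, $\delta$-stable minimal immersion with $|A|\le1$. Then
\[
0\le\cN(x,e^L)\le C\big(\varepsilon^{-1}+\varepsilon L\big)
\]
for all $x\in M$, $L\ge2$ and $n^{-1/3}\le\varepsilon\le1$.
\end{theorem}

\subsection{Idea of the proof}

The best Hardy constant of a cone of dimension $m$ is $\frac{(m-2)^2}{4}$, while Simons' identity forces $|A|^2$ to be at least about $m/r^2$. An excess $m-n$ in the growth of $M$ therefore costs about $\frac{m-n}{4}$ in $\delta$. We have to show that $m-n=o(1)$, and we do so in two steps.

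First we differentiate the heat kernel in the variable $y$. Bochner's formula produces the bad term $|A\nabla\log H|^2$, which we remove by means of the identity $\diver A^2=\frac12\nabla|A|^2$. This identity was used together with the Green function in \cite{HLW7}. The outcome is a differential inequality in the spirit of Perelman \cite{Per} and Ni \cite{Ni}. It gives $m-n\le C$, and it shows that $2t|A|^2\le1+o(1)$ on most of the support of the heat kernel.

Next we differentiate in the variable $x$ and use the Fisher metric of the heat kernel. Its Bochner formula has recently been applied to volume growth under lower Ricci bounds by Ge \cite{Ge}, Antonelli \cite{Ant} and Koirala \cite{Koi}; see also Chow--Koirala \cite{CK}. We have no useful lower Ricci bound. Instead, the harmonicity of the coordinate functions shows that the Fisher metric dominates the Euclidean one. The difference can persist over many scales only where $2t|A|^2$ exceeds $1$, and the first step leaves almost no room for that. This gives $m-n=o(1)$.

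Finally, we test \eqref{eq:stab} with $|A|\,r\sqrt\Gamma$, where $\Gamma$ is a truncated Green function. The computation follows the pattern of \cite{Sim,SSY}. The terms that would be too large to estimate are removed by two exact identities.

\medskip
Section \ref{sec:notation} fixes the notation. Section \ref{sec:heat} contains the first step, and Section \ref{sec:entropy} proves Theorem \ref{thm:entropy}. In Section \ref{sec:window} we find a long range of times on which the heat kernel is nearly Gaussian and the curvature does not decay. Theorem \ref{thm:main} is proved in Section \ref{sec:test}, and Proposition \ref{prop:leaf} in Section \ref{sec:leaf}.

\section{Notation and definitions}\label{sec:notation}

Let $X:(M^n,g)\to\R^{n+1}$ be a minimal immersion with unit normal $\nu$. We identify tangent vectors with their images and write $v^\top$ for the tangential part of $v\in\R^{n+1}$. We put $A(u,v)=-\lp D_uv,\nu\rp$ and $S=|A|^2$. The equations of Gauss, Codazzi and Simons give
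\begin{equation}\label{eq:basic}
\Ric=-A^2,\qquad\diver A^2=\tfrac12\nabla S,\qquad\Delta S=2|\nabla A|^2-2S^2 .
\end{equation}
Given a base point $o\in M$, we translate so that $X(o)=0$ and put $r=|X|$. Then $\nabla X^\top=g-\lp X,\nu\rp A$ and $\Delta r^2=2n$.

\textit{In Sections \ref{sec:notation}--\ref{sec:test}, $M$ satisfies the hypotheses of Theorem \ref{thm:entropy}, and $n$ is larger than a suitable absolute constant. The letters $C$ and $c$ denote positive absolute constants. They do not depend on $n$, $\delta$, $M$ or $o$.}

Since $S\le1$, the manifold $M$ has bounded geometry. Hence $H$ has unit mass and two-sided Gaussian bounds \cite{LY}, and $t|\nabla\log H|^2\le C(n)(1+d^2/t)$ for $t\le1$ \cite{Kot}. For $t$ in a compact subset of $(0,\infty)$, interior parabolic estimates show that the derivatives of $\log H$ grow at most polynomially in the distance $d$. These facts justify all integrations by parts and differentiations under the integral sign below. The short-time asymptotics of $H$ give $\cN(x,t)\to0$ as $t\to0$. The constants in these qualitative statements do not enter our estimates.

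Let $P_t$ be the heat semigroup. We write $H=H(o,\cdot,t)=e^{-f}$ and
\[
\E u=\E_tu=\int_MuH,\qquad\E[u;F]=\int_FuH .
\]
We put $\tau=\log t$, and a prime denotes $\partial_\tau=t\partial_t$. The following quantities are scale invariant:
\begin{gather*}
\hA=\sqrt{2t}\,A,\qquad a=2tS,\qquad b=4t^2|\nabla A|^2,\qquad z=\frac{X}{\sqrt{2t}},\qquad Z=\frac{|z|^2-n}{\sqrt n},\\
\xi=\sqrt{2t}\,\nabla f,\qquad\zeta=\xi-z,\qquad\Sigma=2t\nabla^2f-g,\qquad\omega=\hA\xi .
\end{gather*}
The vectors $z$ and $\zeta$ take values in $\R^{n+1}$. On a hyperplane $\zeta$ and $\Sigma$ vanish. We also set
\[
\alpha(\tau)=\E a,\qquad\eta(\tau)=\E|\zeta|^2 .
\]
Direct differentiation and the heat equation give, for a tangent vector $v$,
\begin{gather}
\sqrt{2t}\,D_v\zeta=\Sigma v-\lp\omega,v\rp\nu,\qquad\sqrt{2t}\,\nabla\zeta^\top=\Sigma-\lp\zeta,\nu\rp\hA,\label{eq:dzeta}\\
2H'=\big(|\xi|^2-n-\tr\Sigma\big)H.\label{eq:heat}
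\end{gather}
For a tangent vector field $W$, integration by parts reads
\begin{equation}\label{eq:ibp}
\E\big[\sqrt{2t}\,\diver W\big]=\E\lp W,\xi\rp .
\end{equation}
Taking $W=z^\top$ gives $\E\lp z,\xi\rp=n$, and $\Delta r^2=2n$ gives $\E|z|^2=n$. Together with the choice $W=\xi$, this yields
\begin{equation}\label{eq:eta}
\eta=\E|\xi|^2-n=\E\tr\Sigma .
\end{equation}
In particular, $\eta$ stays bounded as $t\to0$. Since $\partial_t\int_MfH=\E|\nabla f|^2$, we also have
\begin{equation}\label{eq:N}
2\cN(o,t)=\int_{-\infty}^{\log t}\eta\,d\tau\ge0 .
\end{equation}

\begin{lemma}\label{lem:conc}
$\E e^{|Z|}\le C$. In particular, $\E Z^4\le C$, and the set $\{|z|^2\notin(\frac n2,2n)\}$ has $H$-measure at most $Ce^{-\sqrt n/2}$.
\end{lemma}

\begin{proof}
Let $|\lambda|\le\frac12$. For $0\le s\le t$ put $k=1-\lambda(t-s)/t$ and $v=k^{-n/2}\exp(\lambda r^2/4tk)$. Then
\[
(\partial_s+\Delta)v=\frac{\lambda^2}{4t^2k^2}\big(|X^\top|^2-r^2\big)v\le0 .
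\]
So $\E_sv$ is nonincreasing in $s$, which gives $\E e^{\lambda|z|^2/2}\le(1-\lambda)^{-n/2}$. Now take $\lambda=\pm2/\sqrt n$.
\end{proof}

\section{Estimates along the heat flow}\label{sec:heat}

We will use twice the Bochner formula for a positive solution $w$ of the heat equation:
\begin{equation}\label{eq:boch}
(\partial_t-\Delta)\frac{|\nabla w|^2}{w}=-2w\big(|\nabla^2\log w|^2-|A\nabla\log w|^2\big).
\end{equation}

\begin{lemma}\label{lem:id}
The following identities hold:
\begin{align}
\eta'+\eta+\E|\Sigma|^2&=\E|\omega|^2,\label{eq:id1}\\
\E|\omega|^2&=\E\lp\hA^2,\Sigma\rp+\alpha',\label{eq:id2}\\
\alpha'&=\alpha+\E b-\E a^2.\label{eq:id3}
\end{align}
Moreover, $4\delta\alpha\le n+\eta$. If $\psi=(\sqrt a-k)_+$ for a constant $k\ge0$, then
\begin{equation}\label{eq:id4}
4\delta\,\E[a\psi^2]\le\E\big[(n+\tr\Sigma)\psi^2\big]+4\E b+2\alpha-2(\E\psi^2)' .
\end{equation}
\end{lemma}

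\begin{proof}
Integrating \eqref{eq:boch} with $w=H$ gives $(\E|\xi|^2)'=\E|\xi|^2-\E|g+\Sigma|^2+\E|\omega|^2$. By \eqref{eq:eta}, this is \eqref{eq:id1}.

We have $\nabla^2H=H(df\otimes df-\nabla^2f)$. By \eqref{eq:basic},
\[
\E|A\nabla f|^2-\E\lp A^2,\nabla^2f\rp=\int_M\lp A^2,\nabla^2H\rp=\frac12\int_MS\Delta H=\frac12\partial_t\E S .
\]
Multiplying by $4t^2$ gives \eqref{eq:id2}. The identity \eqref{eq:id3} is $\partial_t\E S=\E\Delta S$ combined with \eqref{eq:basic}.

For a Lipschitz function $\psi$, let
\[
\Lambda=\int_M\psi^2\Delta H=\E\lp\nabla\psi^2,\nabla f\rp=\E\big[\psi^2(|\nabla f|^2-\Delta f)\big].
\]
Testing \eqref{eq:stab} with $\psi\sqrt H$ and multiplying by $8t$, we get
\[
4\delta\,\E[a\psi^2]\le8t\,\E|\nabla\psi|^2-2t\Lambda+\E\big[(n+\tr\Sigma)\psi^2\big].
\]
For $\psi=1$ this is $4\delta\alpha\le n+\eta$. For $\psi=(\sqrt a-k)_+$ we have $8t|\nabla\psi|^2\le4b$ and
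\[
t\Lambda=(\E\psi^2)'-\E[\psi\sqrt a]\ge(\E\psi^2)'-\alpha .
\]
This gives \eqref{eq:id4}.
\end{proof}

\begin{proposition}\label{prop:bounds}
Let $I$ be an interval of length at most one, and let $\tau_1<\tau_2$. Then
\begin{enumerate}[\normalfont(a)]
\item\label{it:a} $\alpha+\eta\le C$ at all times, and $\displaystyle\int_I\E\big[|\Sigma|^2+|\omega|^2+a^2+b\big]\,d\tau\le C$;
\item\label{it:b} $\displaystyle0\le\int_{\tau_1}^{\tau_2}\E b\,d\tau\le\alpha(\tau_2)-\alpha(\tau_1)+\frac{C(1+\tau_2-\tau_1)}{\sqrt n}$;
\item\label{it:c} $\displaystyle\int_I\E[a^2;a\ge2]\,d\tau\le\frac Cn$ and $\displaystyle\int_I\E(a-1)_+^2\,d\tau\le Cn^{-2/3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\lp\hA^2,\Sigma\rp\le a|\Sigma|$, the identities \eqref{eq:id1} and \eqref{eq:id2} give
\begin{equation}\label{eq:ode}
(\eta-\alpha)'+\eta+\tfrac12\E|\Sigma|^2\le\tfrac12\E a^2 .
\end{equation}
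Take $k=0$ in \eqref{eq:id4} and eliminate $\E b$ by \eqref{eq:id3}. As $4\delta\ge n-3$ and $|\tr\Sigma|\le\sqrt n|\Sigma|$,
\begin{equation}\label{eq:ssy}
(n-7)\E a^2\le(n-2)\alpha+\sqrt n\,\E[a|\Sigma|]+2\alpha' .
\end{equation}
For $n\ge28$ we have $\sqrt n\,a|\Sigma|\le(\frac n2-7)a^2+|\Sigma|^2$, and therefore
\begin{equation}\label{eq:a2}
\E a^2\le2\alpha+\tfrac2n\E|\Sigma|^2+\tfrac4n\alpha' .
\end{equation}
Put $\Psi=\eta-(1+\frac2n)\alpha$. Inserting \eqref{eq:a2} into \eqref{eq:ode}, we obtain
\begin{equation}\label{eq:Psi}
\Psi'+\eta+\tfrac14\E|\Sigma|^2\le\alpha\le\frac{n+\eta}{n-3}\le2+\frac\eta4 .
\end{equation}
Since $\Psi\le\eta$, it follows that $\Psi'\le2-\frac34\Psi$. The function $\Psi$ is bounded as $\tau\to-\infty$, so $\Psi\le3$ at all times. Then $\eta\le3+2\alpha\le7+\frac\eta2$, which bounds $\eta$ and $\alpha$. Integrating \eqref{eq:Psi}, \eqref{eq:a2}, \eqref{eq:id3} and \eqref{eq:id1} over $I$, in this order, proves \ref{it:a}.

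By \eqref{eq:ssy} and \ref{it:a}, we have $\int_I(\E a^2-\alpha)\,d\tau\le C/\sqrt n$. Together with \eqref{eq:id3}, this proves \ref{it:b}.

For \ref{it:c}, take $k=1$ in \eqref{eq:id4}. Then $\psi^2\le a$ and $\psi^4\le(a-1)\psi^2$. Hence
\[
\sqrt n\,\psi^2|\Sigma|\le\tfrac n2(a-1)\psi^2+\tfrac12|\Sigma|^2,
\]
and we find
\[
\tfrac n2\,\E[(a-1)\psi^2]\le3\E a^2+\tfrac12\E|\Sigma|^2+4\E b+2\alpha-2(\E\psi^2)' .
\]
Thus $\int_I\E[(a-1)\psi^2]\,d\tau\le C/n$. The integrand equals $(a-1)_+^3/(\sqrt a+1)^2$. This is at least $a^2/24$ where $a\ge2$, and at least $(a-1)_+^3/6$ where $a\le2$. The claim follows from H\"older's inequality.
\end{proof}

\section{The Fisher metric and the entropy estimate}\label{sec:entropy}

We first show that the entropy is bounded when the base point is typical for the heat kernel.

\begin{lemma}\label{lem:typical}
For every $T>0$ we have $\E_{T/2}\big[\cN(\cdot,T/2)\big]\le C$.
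\end{lemma}

\begin{proof}
Apply \eqref{eq:ode} with an arbitrary base point $x$. Since $a\le2t$, it gives $(\eta-\alpha)'+(\eta-\alpha)\le2t^2$. Hence $\eta\le\alpha+t^2$, which tends to $0$ with $t$. Integrating \eqref{eq:ode} from $\tau=-\infty$ and using \eqref{eq:N}, we get
\[
\cN(x,t)\le tP_tS(x)+\int_0^ts\,P_s(S^2)(x)\,ds .
\]
Take $t=T/2$ and integrate in $x$ against $H(o,x,T/2)$. By the semigroup property, the result is at most
\[
\frac14\alpha(\log T)+\frac14\int_{\log(T/2)}^{\log T}\E a^2\,d\tau .
\]
This is bounded by Proposition \ref{prop:bounds}\ref{it:a}.
\end{proof}

The Fisher metric is the tensor
\[
\cI(x,s)=\int_M\frac{d_xH\otimes d_xH}{H}(x,y,s)\,dy .
\]
It equals $g/2s$ on a hyperplane. We put $\hat\cI=\cI-g/2s$ and $J=\tr\hat\cI$. Since $(\partial_s-\Delta)(w\log w)=-|\nabla w|^2/w$ for a positive solution $w$ of the heat equation,
\begin{equation}\label{eq:NJ}
(\partial_s-\Delta)\cN=J .
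\end{equation}

\begin{lemma}\label{lem:fisher}
We have $\hat\cI\ge0$. For every $\kappa\ge0$,
\[
(\partial_s-\Delta)J\le2\kappa J+\tfrac12(S-\kappa)_+^2+\frac Ss .
\]
\end{lemma}

\begin{proof}
Fix $x$ and a unit vector $v\in T_xM$, and put $\ell(y)=\lp X(y)-X(x),v\rp$. The function $\ell$ is harmonic, so $P_s\ell=\ell$. Differentiating at $x$ in the direction $v$ gives $\int\ell\,\partial_vH\,dy=1$. Since $\Delta\ell^2\le2$ and $\ell(x)=0$, we have $\int\ell^2H\,dy\le2s$. The Cauchy--Schwarz inequality now yields $1\le2s\,\cI(v,v)$. Thus $\hat\cI\ge0$.

The heat kernel has unit mass, so $\int H\nabla_x^2\log H\,dy=-\cI$. Hence $\int H|\nabla^2_x\log H|^2dy\ge|\cI|^2$. Integrating \eqref{eq:boch} in $y$, we get
\[
(\partial_s-\Delta)\tr\cI\le-2|\cI|^2+2\lp A^2,\cI\rp,
\]
that is,
\[
(\partial_s-\Delta)J\le-2|\hat\cI|^2-\frac{2J}s+2\lp A^2,\hat\cI\rp+\frac Ss .
\]
Let $B$ be the positive part of $A^2-\kappa g$. Then $|B|\le\tr B\le(S-\kappa)_+$. Because $\hat\cI\ge0$, we have $J\ge0$ and
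\[
2\lp A^2,\hat\cI\rp-2|\hat\cI|^2\le2\kappa J+2\lp B,\hat\cI\rp-2|\hat\cI|^2\le2\kappa J+\tfrac12|B|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
We may take $x=o$. The lower bound is \eqref{eq:N}. Let $T=e^L$, and for $0<t<T$ put
\[
j(t)=\E_t\big[J(\cdot,T-t)\big]\ge0 .
\]
By \eqref{eq:NJ}, the derivative in $t$ of $\E_t[\cN(\cdot,T-t)]$ is $-j$. Lemma \ref{lem:typical} and the inequality $\cN\ge0$ then give
\begin{equation}\label{eq:Nj}
\cN(o,T)\le C+\int_0^{T/2}j\,dt,\qquad\int_{T/2}^{3T/4}j\,dt\le C .
\end{equation}
In particular, there is $t_1=e^{\tau_1}\in[T/2,3T/4]$ with $t_1j(t_1)\le C$. By Lemma \ref{lem:fisher},
\begin{equation}\label{eq:jode}
\partial_tj\ge-2\kappa j-\tfrac12\E(S-\kappa)_+^2-\frac{\E S}{T-t}.
\end{equation}
Choose $\kappa=(1-\varepsilon)/2t$ and write $u(\tau)=tj(t)$. Then \eqref{eq:jode} becomes
\[
u'\ge\varepsilon u-\frac18\E(a-1+\varepsilon)_+^2-\frac{\alpha t}{2(T-t)} .
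\]
We integrate over $[0,\tau_1]$ and use Proposition \ref{prop:bounds}\ref{it:a} and \ref{it:c}. As $n^{-2/3}\le\varepsilon^2$, this gives
\[
u(0)+\varepsilon\int_0^{\tau_1}u\,d\tau\le C+C\varepsilon^2L .
\]
For $t\le1$ we use \eqref{eq:jode} with $\kappa=0$. Since $S\le1$, it gives $\partial_tj\ge-1$, so that $j\le u(0)+1$ on $(0,1]$. Altogether
\[
\int_0^{T/2}j\,dt\le u(0)+1+\int_0^{\tau_1}u\,d\tau\le C(\varepsilon^{-1}+\varepsilon L),
\]
and the theorem follows from \eqref{eq:Nj}.
\end{proof}

\section{A long range of nearly Gaussian scales}\label{sec:window}

In this section and the next we assume in addition that $S(o)\ge\frac12$.

Since $\Delta S\ge-2S^2\ge-2S$, we have $P_tS(o)\ge\frac12e^{-2t}$. Hence $\alpha\ge c_0:=e^{1-2e}$ for $\tau\in[0,1]$. Let $L$ be the first $\tau\in[1,n^2]$ at which $\alpha(\tau)=c_0/4$, and let $L=n^2$ if there is no such time. By Proposition \ref{prop:bounds}\ref{it:b},
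\begin{equation}\label{eq:L}
L\ge c\sqrt n,\qquad\alpha\ge\frac{c_0}4\text{ on }[0,L],\qquad\alpha\le\frac{c_0}2\text{ on }[L-1,L]\text{ if }L<n^2 .
\end{equation}
We denote averages over this range by
\[
\bE u=\frac1L\int_0^L\E u\,d\tau .
\]
Proposition \ref{prop:bounds} gives
\begin{equation}\label{eq:avg}
\bE\big[a^2+|\omega|^2\big]\le C,\qquad\bE b\le Cn^{-1/2},\qquad\bE[a^2;a\ge2]\le Cn^{-1}.
\end{equation}
We fix a smooth function $\theta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Its derivative is written $\dot\theta$.

\begin{proposition}\label{prop:gauss}
We have
\[
\bE|\zeta|^2\le Cn^{-1/4},\qquad\bE|\Sigma|^2\le Cn^{-1/8},\qquad\bE|\zeta|^4\le Cn^{7/8},\qquad\bE\big[a|\zeta|^2\big]\le Cn^{-1/16}.
\]
\end{proposition}

\begin{proof}
The first bound follows from \eqref{eq:N}, \eqref{eq:L} and Theorem \ref{thm:entropy} with $\varepsilon=n^{-1/4}$.

For the second bound, let $\Theta=\theta(a)\hA^2$. Averaging \eqref{eq:id1} and \eqref{eq:id2}, and then using \eqref{eq:L} and \eqref{eq:avg}, we get
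\[
\bE|\Sigma|^2\le\bE\lp\hA^2,\Sigma\rp+\frac CL\le\bE\lp\Theta,\Sigma\rp+Cn^{-1/2}.
\]
Apply \eqref{eq:ibp} to $W=\Theta\zeta^\top$. By \eqref{eq:dzeta},
\[
\E\lp\Theta,\Sigma\rp=\E\Big[\lp\Theta\xi,\zeta\rp-\sqrt{2t}\,\lp\diver\Theta,\zeta\rp+\lp\zeta,\nu\rp\lp\Theta,\hA\rp\Big].
\]
We have $a\le3$ on the support of $\Theta$, and $\sqrt{2t}\,|\nabla a|\le2\sqrt{ab}$. Together with $\diver\hA^2=\frac12\nabla a$, this gives
\[
|\Theta\xi|\le C|\omega|,\qquad\sqrt{2t}\,|\diver\Theta|\le C\sqrt b,\qquad|\lp\Theta,\hA\rp|\le C .
\]
Therefore $\bE\lp\Theta,\Sigma\rp\le C(\bE|\zeta|^2)^{1/2}\le Cn^{-1/8}$.

For the third bound, apply \eqref{eq:ibp} to $W=|\zeta|^2\zeta^\top$. We have $\lp\zeta^\top,\xi\rp=|\zeta|^2+\lp\zeta,z\rp$ and $\tr\hA=0$. So \eqref{eq:dzeta} gives
\[
\E|\zeta|^4\le\E\Big[|\zeta|^3|z|+|\zeta|^2\big((\sqrt n+2)|\Sigma|+2|\omega|\big)\Big].
\]
We use Young's inequality, treating the sets $\{|z|^2\le2n\}$ and $\{|z|^2>2n\}$ separately in the first term. This yields
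\[
\E|\zeta|^4\le C\,\E\big[n|\zeta|^2+n|\Sigma|^2+|\omega|^2\big]+C\,\E\big[|z|^4;|z|^2>2n\big].
\]
The last term is bounded by Lemma \ref{lem:conc}. Hence $\bE|\zeta|^4\le Cn^{7/8}$.

Finally,
\[
\bE\big[a|\zeta|^2\big]\le2\,\bE|\zeta|^2+\bE[a^2;a\ge2]^{1/2}\big(\bE|\zeta|^4\big)^{1/2}\le Cn^{-1/16}.\qedhere
\]
\end{proof}

\section{The test function}\label{sec:test}

\subsection{A truncated Green function}

Choose a function $\chi_0(\tau)$ that vanishes outside $[0,L]$, equals $1$ on $[1,L-1]$, and is monotone on $[0,1]$ and on $[L-1,L]$. Choose a function $\chi_1:[0,\infty)\to[0,1]$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. We take $\sqrt{\chi_0}$ and $\sqrt{\chi_1}$ to be smooth, with derivatives bounded by $C$. Put
\[
\chi=\chi_0(\tau)\chi_1\big(|z|^2/n\big),\qquad\Gamma=\int_0^\infty\chi H\,dt,\qquad V=r\nabla\Gamma+(n-2)\Gamma\nabla r .
\]
Then $|(\sqrt\chi)'|+r|\nabla\sqrt\chi|\le C$. The vector field $V$ would vanish if $\Gamma$ were a multiple of $r^{2-n}$. Quotients by $\Gamma$ are taken to be zero where $\Gamma=0$. We consider the following integrals over $M$:
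\begin{align*}
\cM&=\int S\Gamma,&\cK&=\int|\nabla A|^2r^2\Gamma,&\cU&=\int\frac{S|V|^2}{\Gamma},\\
\cE&=\int S\Gamma\big(1-|\nabla r|^2\big),&\cA&=\int|A\nabla r|^2\Gamma,&D&=\int\lp\nabla(Sr^2),\nabla\Gamma\rp .
\end{align*}

\begin{lemma}\label{lem:errors}
We have $\cM\ge cL$, $D\ge-CL/n$, and
\[
\cK\le Cn^{1/2}L,\qquad\cA\le Cn^{-1}L,\qquad\cE\le Cn^{-17/16}L,\qquad\cU\le Cn^{15/16}L .
\]
\end{lemma}

\begin{proof}
For a function $u$ on $M$ we have $\int u\Gamma=\frac L2\bE[2tu\chi]$. By Lemma \ref{lem:conc} and \eqref{eq:avg},
\[
\bE\big[a;|z|^2\notin(\tfrac n2,2n)\big]\le Ce^{-\sqrt n/4}.
\]
So $\cM=\frac L2\bE[a\chi]\ge cL$ by \eqref{eq:L}. Also $\cK=\frac L2\bE[b|z|^2\chi]\le Cn^{1/2}L$. Next,
\[
1-|\nabla r|^2=\frac{\lp\zeta,\nu\rp^2}{|z|^2},\qquad|z|\hA\nabla r=\omega-\hA\zeta^\top .
\]
We use these formulas where $|z|^2>\frac n2$. Elsewhere we use $1-|\nabla r|^2\le1$ and $|\hA\nabla r|^2\le a$. With \eqref{eq:avg} and Proposition \ref{prop:gauss}, this gives the bounds for $\cE$ and $\cA$.

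\medskip
\noindent\textit{Estimate of $\cU$.}
At each point of $M$ we have $\int_0^\infty\partial_t\big(t\,\theta(a)\chi H\big)dt=0$. Therefore
\[
V=\int_0^\infty\Big[r\nabla(\chi H)+(n-2)\chi H\nabla r+2\partial_t\big(t\,\theta(a)\chi H\big)\nabla r\Big]dt .
\]
We expand the integrand using \eqref{eq:heat} and $r\nabla f=|z|\xi=|z|\zeta^\top+|z|^2\nabla r$. It equals $\sqrt\chi\,H\,(\sqrt\chi\,B_0+B_1)$, where
\begin{align*}
B_0&=-|z|\zeta^\top+\theta(a)\big(|\xi|^2-|z|^2-\tr\Sigma\big)\nabla r+\big(1-\theta(a)\big)\big(n-2-|z|^2\big)\nabla r,\\
B_1&=2r\nabla\sqrt\chi+\big(2a\dot\theta(a)\sqrt\chi+4\theta(a)(\sqrt\chi)'\big)\nabla r .
\end{align*}
Note that $|B_1|\le C$. By the Cauchy--Schwarz inequality in $t$,
\[
\cU\le\tfrac L2\,\bE\big[a|\sqrt\chi B_0+B_1|^2\big].
\]
We have $|z|^2\le3n$ on the support of $\chi$, and $a\le3$ on the support of $\theta(a)$. Moreover $|\xi|^2-|z|^2=|\zeta|^2+2\lp z,\zeta\rp$. Hence
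\[
a|\sqrt\chi B_0+B_1|^2\le C\big(na|\zeta|^2+|\zeta|^4+n|\Sigma|^2+naZ^2\mathbf 1_{\{a\ge2\}}+a\big).
\]
Lemma \ref{lem:conc} and \eqref{eq:avg} give $\bE[aZ^2;a\ge2]\le Cn^{-1/2}$. The other terms are estimated in Proposition \ref{prop:gauss}. This proves the bound for $\cU$.

\medskip
\noindent\textit{Estimate of $D$.}
Integrate by parts on $M$, use $\Delta H=\partial_tH$, and integrate by parts in $t$. This gives
\[
D=\int_0^\infty\E\Big[Sr^2\,\partial_t\chi+\big\lp\nabla\chi,\nabla(Sr^2)+Sr^2\nabla f\big\rp\Big]dt .
\]
Here $Sr^2=a|z|^2$. The terms in which $\chi_1$ is differentiated are supported in $\{2n\le|z|^2\le3n\}$. Their sum is bounded in absolute value by
\[
CnL\,\bE\big[a+\sqrt{ab}+a|\xi|;\,|z|^2\ge2n\big].
\]
We have $\bE|\xi|^4\le C\,\bE[|z|^4+|\zeta|^4]\le Cn^2$. So H\"older's inequality and Lemma \ref{lem:conc} show that this sum is at most $CL/n$ in absolute value. In the remaining term we use $\big||z|^2\chi_1-n\big|\le\sqrt n|Z|$ and Proposition \ref{prop:bounds}\ref{it:a} on the two intervals where $\chi_0'\ne0$. We obtain
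\[
D\ge n\int_0^L\chi_0'\alpha\,d\tau-C\sqrt n-\frac{CL}n .
\]
If $L<n^2$, then $\int\chi_0'\alpha\,d\tau\ge c_0/2$ by \eqref{eq:L}, so the first term dominates the second. If $L=n^2$, then the first two terms are at least $-Cn=-CL/n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that there is a complete, nonflat, two-sided, $\delta$-stable minimal hypersurface with $\delta\ge\delta_n$. We must show that $\delta\le\delta_n+Cn^{-1/16}$. By point-picking and passing to a limit \cite{Whi}, we may assume that its curvature is bounded. We rescale so that $\sup S=1$ and choose $o$ with $S(o)\ge\frac12$. Since $4\delta_n\ge n-3$, all the results above apply.

Let $w=r^2\Gamma$, so that $\nabla w=r\big(V-(n-4)\Gamma\nabla r\big)$. Put
\[
Q=\int\lp\nabla S,\nabla w\rp .
\]
Simons' identity gives $\int S^2w=\cK+\frac12Q$. We test \eqref{eq:stab} with $|A|\sqrt w\in W^{1,2}(M)$ and use $|\nabla|A||\le|\nabla A|$. This gives
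\begin{equation}\label{eq:main}
(\delta-1)\Big(\cK+\frac Q2\Big)\le\frac14\int\frac{S|\nabla w|^2}{w}.
\end{equation}
To compute the two sides, we introduce
\[
p=2\cM+\int\Gamma r\lp\nabla r,\nabla S\rp,\qquad q=\int S\lp V,\nabla r\rp,\qquad Y=\int r\lp\nabla S,V\rp .
\]
By Lemma \ref{lem:errors},
\[
|Y|\le2\sqrt{\cK\,\cU}\le Cn^{3/4}L .
\]

The Cauchy--Schwarz inequality is too weak for $p$ and $q$, so we use two identities. First, $\int\diver(S\Gamma X^\top)=0$ says that
\[
(p-2\cM)+n\cM+q-(n-2)(\cM-\cE)=0,
\]
that is,
\begin{equation}\label{eq:q}
q=-p-(n-2)\cE .
\end{equation}
Second, we insert $r\nabla\Gamma=V-(n-2)\Gamma\nabla r$ into $D=\int\lp r\nabla S+2S\nabla r,r\nabla\Gamma\rp$. With \eqref{eq:q}, this gives
\[
D=Y-(n-2)(p-2\cM)+2q-2(n-2)(\cM-\cE)=Y-np .
\]
Hence
\begin{equation}\label{eq:p}
p=\frac{Y-D}{n}\le Cn^{-1/4}L .
\end{equation}
It follows that
\begin{equation}\label{eq:Q}
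\begin{aligned}
Q&=Y-(n-4)(p-2\cM)=2(n-4)\cM+\frac{4Y+(n-4)D}{n}\\
&\ge2(n-4)\cM-Cn^{-1/4}L .
\end{aligned}
\end{equation}
By \eqref{eq:q}, \eqref{eq:p} and Lemma \ref{lem:errors},
\begin{equation}\label{eq:rhs}
\begin{aligned}
\int\frac{S|\nabla w|^2}{w}&=\cU-2(n-4)q+(n-4)^2(\cM-\cE)\\
&=(n-4)^2\cM+\cU+2(n-4)p+n(n-4)\cE\\
&\le(n-4)^2\cM+Cn^{15/16}L .
\end{aligned}
\end{equation}

It remains to bound $\cK$ from below. Write $r_i$ for the components of $\nabla r$. The Codazzi equation says that $A_{ij,k}$ is totally symmetric, so
\begin{align*}
0&\le\sum_{i,j,k}\big(rA_{ij,k}+A_{ij}r_k+A_{jk}r_i+A_{ki}r_j\big)^2\\
&=r^2|\nabla A|^2+3r\lp\nabla r,\nabla S\rp+3S|\nabla r|^2+6|A\nabla r|^2 .
\end{align*}
We integrate against $\Gamma$ and use \eqref{eq:p} to get
\begin{equation}\label{eq:K}
\cK\ge3\cM-3p-6\cA\ge3\cM-Cn^{-1/4}L .
\end{equation}

Now insert \eqref{eq:Q}, \eqref{eq:rhs} and \eqref{eq:K} into \eqref{eq:main}, and divide by $\cM\ge cL$:
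\[
(\delta-1)\big(n-1-Cn^{-1/4}\big)\le\frac{(n-4)^2}{4}+Cn^{15/16}.
\]
Since $1+\frac{(n-4)^2}{4(n-1)}=\delta_n+\frac2{n-1}$, we conclude that $\delta\le\delta_n+Cn^{-1/16}$.

Thus, for a suitable $C_0$, every hypersurface as in Theorem \ref{thm:main} has $A\equiv0$. It is then a complete connected cover of a hyperplane, and hence a hyperplane. \qed

\section{Smooth examples at the Simons threshold}\label{sec:leaf}

\begin{proof}[Proof of Proposition \ref{prop:leaf}]
Let $p=\lfloor\frac{n-1}2\rfloor$ and $q=n-1-p\ge p$. The cone $\{q|x|^2=p|y|^2\}$ in $\R^{p+1}\times\R^{q+1}$ is area-minimizing \cite{BDG,Law}. By Hardt--Simon \cite[Theorem 2.1]{HS}, the region $\{q|x|^2>p|y|^2\}$ contains a smooth, properly embedded, area-minimizing hypersurface $M$. It is unique up to dilation, and it is a radial graph with $h:=\lp X,\nu\rp>0$, where $X=(x,y)$. By uniqueness, $M$ is invariant under $O(p+1)\times O(q+1)$.

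The profile curve of $M$ starts on the axis $\{y=0\}$. Let $(r,\vartheta)$ be its polar coordinates, with $\vartheta=0$ on that axis. Since $\Delta r^2=2n$, every critical point of $r$ on the curve is a strict local minimum. So $r$ increases along the curve.

Put $\sigma=h/r$ and $\gamma=|\nabla r|=\sqrt{1-\sigma^2}$. The principal curvatures, multiplied by $r$, are
\[
\lambda_1=\sigma+\gamma\tan\vartheta\ \ (p\text{ times}),\qquad\lambda_2=\sigma-\gamma\cot\vartheta\ \ (q\text{ times}),\qquad\lambda_0=-p\lambda_1-q\lambda_2 .
\]
They satisfy $\lambda_1\lambda_2=\sigma(\lambda_1+\lambda_2)-1$. Therefore
\begin{align*}
r^2S&=n-1+\lambda_0^2-(\lambda_1+\lambda_2)\big(\lambda_0+(n-1)\sigma\big),\\
(n-1)(\lambda_1+\lambda_2)&=-2\lambda_0+(q-p)(\lambda_1-\lambda_2).
\end{align*}
Let $k=\lambda_0/\sigma$. Since $\lambda_1\ge\lambda_2$, these two formulas show that
\begin{equation}\label{eq:leaf}
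r^2S\le n-1+4\sigma^2\qquad\text{wherever }-2\le k\le0 .
\end{equation}

We claim that $-2<k<0$ everywhere. From $\nabla h=AX^\top$ we get $k=d\log h/d\log r$. The Jacobi equation $\Delta h=-Sh$ then becomes
\[
\gamma^2\Big(r\frac{dk}{dr}+k^2-2k\Big)=-nk-r^2S .
\]
On the axis, $k=-p/(q+1)\in(-1,0)$. At a point where $k=0$ we have $\gamma^2r\,dk/dr=-r^2S<0$, because $\lambda_1>0$. At a point where $k=-2$, \eqref{eq:leaf} gives
\[
\gamma^2r\frac{dk}{dr}=2n-r^2S-8\gamma^2\ge n-7>0 .
\]
So $k$ cannot reach $0$ or $-2$, and \eqref{eq:leaf} holds on all of $M$.

The positive function $u=r^{-(n-2)/2}$ satisfies
\[
\frac{r^2\Delta u}{u}=-\frac{(n-2)^2}4-\frac{n^2-4}4\sigma^2 .
\]
Since $4\delta_n\le\frac{n^2-4}{4}$, \eqref{eq:leaf} gives $\Delta u+\delta_nSu\le0$. Multiplying by $\varphi^2/u$ and integrating by parts shows that $M$ is $\delta_n$-stable.
\end{proof}

\end{document}
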